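\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,citecolor=blue,linkcolor=red]{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\ricc}{\mathrm{Ric}}
\newcommand{\scal}{\mathrm{Scal}}
\newcommand{\vol}{\mathrm{Vol}}
\newcommand{\laess}{\lambda_{1}^{\operatorname{ess}}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[Cartan--Hadamard manifolds without spectral gap]
{Cartan--Hadamard manifolds without spectral gap\\ and without coarse embeddings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
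In every dimension $n\geq4$ we construct a Cartan--Hadamard manifold with scalar curvature at most $-1$ whose essential spectrum reaches zero. Its asymptotic rank is less than $n$, so Gromov's conjecture on linear isoperimetric inequalities fails for general Cartan--Hadamard manifolds. The critical decay for bounded solutions of the Poisson equation on this manifold is the Euclidean one. The same manifold has infinite asymptotic dimension, and for $n\geq5$ it admits no coarse embedding into a Hilbert space.
\end{abstract}

\maketitle

\section{Introduction}

Consider the Poisson equation
$$
-\Delta u=f
$$
on a Cartan--Hadamard manifold $(M^n,g)$, that is, a complete simply connected manifold with sectional curvature $K\leq0$. Fix $p\in M$. For $n\geq3$, comparison with $\RR^n$ gives a bounded solution as soon as
$$
|f(x)|\leq C\big(1+d(p,x)\big)^{-2-\eps}.
$$
On hyperbolic space the exponent $2$ drops to $1$. The gain comes from a spectral gap, and this paper is concerned with the question of which Cartan--Hadamard manifolds have one.

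The quadratic rate is the one found by Ni--Shi--Tam \cite{nst} under nonnegative Ricci curvature. Munteanu--Sesum \cite{ms} solved the equation for sources of order $d^{-1-\eps}$ when $\lambda_1(M)>0$ and the Ricci curvature is bounded below, and Munteanu--Sung--Wang \cite{msw} showed that the solution is bounded. Catino--Monticelli--Punzo \cite{cmp} proved existence under the weaker hypothesis $\laess(M)>0$, allowing unbounded curvature. On Cartan--Hadamard manifolds they obtain this hypothesis from a negative upper bound on the Ricci curvature, in the line of McKean \cite{mck} and Setti \cite{set}.

There is one evident obstruction to a spectral gap, namely the presence of larger and larger almost Euclidean balls. It is measured by the \emph{asymptotic rank} of $M$, the largest dimension of a Euclidean ball that can be seen in $M$ at large scales. A conjecture of Gromov \cite{gro}, formulated in terms of the asymptotic rank (see \cite{wen,lsu}), predicts that cycles of dimension at least the asymptotic rank satisfy a linear isoperimetric inequality. Wenger \cite{wen} proved that they satisfy a sub-Euclidean one. For cycles of codimension one, the conjecture says that the evident obstruction is the only one: if the asymptotic rank is less than $n$, then the Cheeger constant is positive, and hence $\lambda_1(M)>0$. In view of Lemma \ref{lem-rank} below, it would extend McKean's theorem to the scalar curvature.

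A related problem is whether the finite dimension of a Cartan--Hadamard manifold is visible in its coarse geometry. One asks whether $M$ must have finite asymptotic dimension \cite{gro}, or at least property A, or at least a coarse embedding into a Hilbert space \cite{yu}. Singular CAT(0) spaces can contain expanders, by a construction of Gromov and Kondo \cite{gro2,kon}, and then they have none of these properties. That construction is not available for manifolds, where the logarithm map at the barycentre rules out expanders \cite{wan,in}. To our knowledge all three questions were open.

Our main theorem answers all of these problems in the negative.

\begin{theorem}\label{teo1}
For every $n\geq4$ there is a smooth Cartan--Hadamard manifold $(M^n,g)$ with the following properties.
\begin{itemize}
\item[(i)] $\scal\leq-1$, and the asymptotic rank of $M$ is at most $n-1$.
\item[(ii)] $\laess(M)=0$, and there are bounded Lipschitz domains $\Omega_i$ with $\mathrm{Area}(\partial\Omega_i)/\vol(\Omega_i)\to0$.
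\item[(iii)] $M$ does not have property A. In particular, its asymptotic dimension is infinite.
\item[(iv)] If $n\geq5$, then $M$ admits no coarse embedding into a Hilbert space.
\end{itemize}
\end{theorem}

We add some comments on the scope of the statement.

The only filling of the $(n-1)$-cycle $\partial\Omega_i$ is $\Omega_i$. Thus (i) and (ii) contradict the linear isoperimetric inequality. They also show that the Ricci curvature in the criteria of \cite{set,cmp} cannot be replaced by the scalar curvature.

We impose no lower curvature bound, and the examples have no cocompact group of isometries. The cocompact case of Gromov's conjecture is therefore untouched. We do not know whether the theorem holds for $n=3$, nor whether (iv) holds for $n=4$.

For the Poisson equation we obtain that negative scalar curvature gives no improvement over the Euclidean exponent.

\begin{cor}\label{cor-1}
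The manifold of Theorem \ref{teo1} can be chosen so that $-\Delta u=f$ has no bounded classical solution whenever
$$
d(p,x)^2f(x)\to+\infty\qquad\text{as }x\to\infty .
$$
In particular, this applies to $f=(1+d(p,\cdot))^{-\gamma}$ for every $\gamma<2$.
\end{cor}

At the cost of one dimension, the last two properties are compatible with strictly negative sectional curvature.

\begin{cor}\label{cor-2}
For $n\geq5$ there is a Cartan--Hadamard $n$-manifold with $K\leq-1$ and without property A. For $n\geq6$ there is one with $K\leq-1$ and without a coarse embedding into a Hilbert space.
\end{cor}

The model for the construction is the cone over $S\times B^{n-3}$, where $S$ is a closed surface of curvature $-\ell^2$ with $\ell$ large and injectivity radius of order one. At distance $\ell$ from the vertex, this cone looks locally like $\HH^2\times\RR^{n-2}$, but it closes up and contains a domain with isoperimetric ratio of order $1/\ell$. The difficulty is to replace the vertex by a smooth region with $K\leq0$.

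We show that a vertex can be smoothed if its link is obtained from a round sphere by an increasing path of metrics with $K<1$. The main step is that such paths can turn a surface in $\Sph^3$ into the double of one of its subsurfaces, provided the boundary of the subsurface is sufficiently sparse. A combinatorial argument then closes up a tiny right-angled hexagon by sparse doublings. For (iv), we finally twist the normal bundle of $S$ by a flat connection with a spectral gap.

Some ingredients have well-known antecedents. Gluing along mirrors is the reflection trick of Davis \cite{dav}, and the twisting is close to Anderson's metrics on vector bundles \cite{and}. The proof of (iii) uses Willett's observation on graphs of large girth \cite{wil}. The obstruction in (iv) is a relative Poincar\'e inequality, of the kind used by Arzhantseva--Tessera \cite{at}.

Section \ref{sec-prel} contains definitions and curvature formulas. Section \ref{sec-cone} deals with the smoothing of cones, and Section \ref{sec-surf} constructs the surfaces $S$. Theorem \ref{teo1} is proved in Section \ref{sec-proof}, and the corollaries in Section \ref{sec-cor}.

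\section{Preliminaries}\label{sec-prel}

If $N$ carries the metric $h$, we write $\lambda N$ for $(N,\lambda^2h)$. Recall that $\laess(M)=\sup_E\lambda_1(M\setminus E)$, where $E$ ranges over compact sets.

The \emph{asymptotic rank} of $M$ is the supremum of those $k$ for which the unit ball of a $k$-dimensional normed space is a Gromov--Hausdorff limit of subsets of $M$, rescaled by factors tending to zero. If $M$ is Cartan--Hadamard, such a ball embeds isometrically in a CAT(0) space, so the norm is Euclidean.

A metric space $X$ has \emph{property A} if for all $R,\eps>0$ there are functions $\phi_j\geq0$, with supports of uniformly bounded diameter, such that $\sum_j\phi_j=1$ and
\begin{equation}\label{eq-A}
\sum_j|\phi_j(x)-\phi_j(y)|\leq\eps\qquad\text{whenever }d(x,y)\leq R.
\end{equation}
This is the form used in \cite{dg}. It is implied by Yu's original condition and by finite asymptotic dimension. A map $F$ between metric spaces is a \emph{coarse embedding} if
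$$
\omega_-(d(x,y))\leq d(F(x),F(y))\leq\omega_+(d(x,y))
$$
for nondecreasing functions $\omega_\pm$ tending to infinity. Property A passes to coarsely embedded spaces.

We use three standard curvature computations. For a metric $dr^2+g_r$, let $A=\frac12g_r^{-1}\partial_rg_r$. The curvature of the planes containing $\partial_r$ is given by the operator $-(\partial_rA+A^2)$, and the other components by the equations of Gauss and Codazzi.

For a metric $h+\Phi(x,t)^2dt^2$ on $N\times\RR$, the slices $N\times\{t\}$ are totally geodesic. Every sectional curvature is a convex combination of a sectional curvature of $h$ and a number
\begin{equation}\label{eq-lapse}
-\Phi^{-1}\nabla_h^2\Phi(e,e),\qquad e\in TN,\ |e|=1.
\end{equation}
No derivatives in $t$ occur.

Finally, the curvature of $\rho^{-2}g$ on the plane with $g$-orthonormal basis $e_1,e_2$ is
\begin{equation}\label{eq-conf}
\rho^2K_g(e_1,e_2)+\rho\big(\nabla^2\rho(e_1,e_1)+\nabla^2\rho(e_2,e_2)\big)-|\nabla\rho|^2 .
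\end{equation}

We also need the following theorem of Marcus--Spielman--Srivastava \cite{mss}: every finite $k$-regular graph has a signing of its edges whose signed adjacency matrix has all eigenvalues at most $2\sqrt{k-1}$. For a cubic graph this gives signs $\varsigma(e)=\pm1$ such that
\begin{equation}\label{eq-mss}
\sum_{e=vv'}\|y(v)-\varsigma(e)y(v')\|^2\geq(3-2\sqrt2)\sum_v\|y(v)\|^2
\end{equation}
for every function $y$ on the vertices with values in a Hilbert space.

The letter $C$ stands for constants that may change from line to line.

\section{Cones over slowly varying metrics}\label{sec-cone}

\begin{lemma}\label{lem-slow}
Let $\Sigma$ be a compact manifold of dimension at least two, possibly with boundary. Let $h_\tau$, $0\leq\tau\leq1$, be a smooth path of metrics on $\Sigma$ with $K<1$ and $\partial_\tau h_\tau\geq-\frac1{10}h_\tau$. Then $(0,\infty)\times\Sigma$ carries a metric $dr^2+g_r$, with $g_r=\varphi(r)^2h_{\tau(r)}$, such that $K\leq0$, $\scal<0$, $\partial_rg_r>0$, and
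$$
g_r=r^2h_0\ \text{ for }r\leq1,\qquad g_r=\lambda^2(r-r_*)^2h_1\ \text{ for large }r,
$$
for some $r_*$ and some $\lambda\in[1,3]$.
\end{lemma}

\begin{proof}
Let $T\geq2$ be large and put $I=[e,e^{T+1}]$. Take $\varphi=r$ on $(0,1]$ and $\varphi''=\beta/r$. Here $\beta$ is smooth, $0\leq\beta\leq1/T$, $\beta=1/T$ on $I$, and $\beta=0$ outside $[1,e^{T+2}]$. Then
$$
1\leq\varphi'\leq3,\qquad r\leq\varphi\leq3r,\qquad 0\leq r\varphi'-\varphi\leq r/T .
$$
Let $\tau(r)=\chi((\log r-1)/T)$, where $\chi=0$ on $(-\infty,0]$, $\chi=1$ on $[1,\infty)$ and $0\leq\chi'\leq2$.

Outside $I$ the metric is a warped product. Its radial curvature is $-\varphi''/\varphi\leq0$, and its tangential curvature is $(K_{h_\tau}-\varphi'^2)/\varphi^2<0$.

On $I$ we have
$$
A=\frac{\varphi'}{\varphi}\,\mathrm{Id}+\frac1rB,\qquad B=\frac{\chi'}{2T}\,h_\tau^{-1}\partial_\tau h_\tau .
$$
Here $B\geq-\frac1{10T}$. Moreover, with norms and derivatives taken with respect to $h_\tau$, we have $|B|+|\nabla B|\leq C/T$ and $|r\partial_rB|\leq C/T^2$. For large $T$ it follows that $A>0$ and
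$$
r^2(\partial_rA+A^2)=\frac{r^2\varphi''}{\varphi}+\Big(\frac{2r\varphi'}{\varphi}-1\Big)B+r\partial_rB+B^2
\geq\frac1{3T}-\frac1{10T}-\frac C{T^2}\geq\frac1{5T}.
$$
Choose $\kappa\in(0,1)$ with $K_{h_\tau}\leq1-\kappa$ for all $\tau$. Since $rA=\mathrm{Id}+O(1/T)$, the Gauss equation bounds the tangential curvatures above by $-\kappa/(2r^2)$. By the Codazzi equation, the mixed components are $O(T^{-1}r^{-2})$.

Every plane has an orthonormal basis $e_1$, $\cos\omega\,e_2+\sin\omega\,\partial_r$ with $e_1,e_2$ tangential. Its curvature is at most
$$
r^{-2}\Big(-\frac\kappa2\cos^2\omega-\frac1{5T}\sin^2\omega+\frac CT|\sin\omega\cos\omega|\Big),
$$
which is negative for large $T$.
\end{proof}

Call a metric $h$ on $\Sph^m$, $m\geq3$, \emph{reachable} if it is the endpoint of a smooth path $h_\tau$ which starts at a round metric of radius $2$ and satisfies $K<1$ and $\partial_\tau h_\tau\geq0$. Paths can be concatenated, and enlarging a metric by a constant factor preserves the condition $K<1$. This gives the following rule.

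\smallskip
\noindent(R) \emph{Suppose that $h_0$ is reachable, and that the path $h_\tau$, $0\leq\tau\leq1$, satisfies $K<1$ and $\partial_\tau h_\tau\geq-\eta h_\tau$ with $\eta\geq0$. Then $e^{\eta}h_1$ is reachable.}

\begin{lemma}\label{lem-cone}
Let $\Sigma=(\Sph^m,h)$ be reachable. There is a Cartan--Hadamard metric on $\RR^{m+1}$ with $\scal<0$ which, in geodesic polar coordinates and after a shift of the radial coordinate, is the cone over $\lambda\Sigma$ outside a ball. Here $\lambda\in[1,3]$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem-slow}. Near $r=0$ the result is the cone over the round sphere of radius $2$. Replace its tip by a cap $ds^2+\psi(s)^2g_{\Sph^m}$, where $\psi$ is convex, equals $\sinh s$ near $0$, and ends with slope $2$.
\end{proof}

\section{Hyperbolic surfaces in reachable spheres}\label{sec-surf}

A closed Riemannian manifold $N$, possibly disconnected, is \emph{attainable} if the product $N\times[-L,L]$ is isometric to a region of a reachable sphere for some $L>0$. The same then holds for every $L$, because stretching the interval is a nondecreasing deformation that does not change the curvature. The aim of this section is to find attainable surfaces of arbitrarily large constant negative curvature.

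\subsection{Product neighbourhoods}

\begin{lemma}\label{lem-basic}
\
\begin{itemize}
\item[(a)] If $N$ is a closed orientable surface, then $\lambda N$ is attainable for all large $\lambda$.
\item[(b)] If $(N,h_0)$ is attainable and $h_\tau$ is a nondecreasing path with $K<1$, then $(N,h_1)$ is attainable.
\item[(c)] If $N$ is a closed totally geodesic hypersurface of a reachable sphere, then $\lambda N$ is attainable for every $\lambda>1$.
\item[(d)] If $\Sigma$ is a reachable sphere, then $\lambda\Sigma$ is attainable for every $\lambda>1$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Choose a metric $g_1$ on $\Sph^3$ containing $N\times[-1,1]$, and a round metric $g_0\leq g_1$. For large $\lambda$, the metric $\lambda^2g_0$ is reachable and the path $\lambda^2((1-\tau)g_0+\tau g_1)$ has $K<1$.

(b) Let $0\leq\chi\leq1$ be supported in $(-1,1)$ and equal to $1$ near $0$. On $N\times[-L,L]$ use the nondecreasing path $h_{\tau\chi(t/L)}+dt^2$. Its curvature differs by $O(1/L)$ from that of a product, so $K<1$ for large $L$.

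(c) This is a standard cut-off argument; compare \cite{bh}. Near $N$ write $g=dz^2+h_z$ and put $\bar g=dz^2+h_0$. Then $g-\bar g=O(z^2)$, and both metrics have $K<1$. Given $\eta>0$, choose $0\leq\chi(z)\leq1$ equal to $1$ near $0$, supported in $|z|\leq\eta$, and with $|z\chi'|+|z^2\chi''|\leq\eta$. Put
$$
g_\tau=(1-\tau\chi)g+\tau\chi\bar g .
$$
The $1$-jets of $g$, $\bar g$ and $g_\tau$ agree up to $O(\eta)$. The second derivatives of $g_\tau$ are the corresponding convex combination of those of $g$ and $\bar g$, up to $O(\eta)$. The same is therefore true of the curvature tensors, and $g_\tau$ has $K<1$ for small $\eta$. Since $|\partial_\tau g_\tau|=O(\eta^2)$ and $g_1=\bar g$ near $N$, rule (R) gives the claim.

(d) Apply (c) to the equator of a round sphere of radius $2$. Then apply (b) to the path defining $\Sigma$, enlarged by $\lambda$.
\end{proof}

\subsection{Doubling a subsurface}

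\begin{proposition}\label{prop-double}
Let $(N,h)$ be an attainable surface with $K\leq0$. Let $U\subset N$ be a compact subsurface with geodesic boundary, and suppose that $N$ is flat near $\partial U$. Assume that every geodesic segment in $U$ orthogonal to $\partial U$ at both ends has length at least $10$. If $DU$ is the double of $U$, then $\lambda DU$ is attainable for every $\lambda>1$.
\end{proposition}

\begin{proof}
Let $s$ be the signed distance from $\partial U$, positive in $U$. Since $K\leq0$, there are no focal points. The hypothesis then shows that $s$ is smooth on $\{0\leq s<5\}$, and there $\nabla^2s\geq0$. Fix $s_0\leq\frac14$ such that $\{|s|<4s_0\}$ is the product $\partial U\times(-4s_0,4s_0)$. We work in a region $N\times[-1,1]$ of a reachable sphere, with parameters $0<2\eps<\delta\ll s_0$.

First we insert a wedge. Choose a smooth nondecreasing function $\phi(s)$ with the following properties:
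\begin{itemize}
\item $\phi=1$ for $s\leq\eps/2$, and $\phi=s/\eps$ for $2\eps\leq s\leq2$;
\item $\phi$ is convex for $s\leq2$ and constant for $s\geq4$;
\item $\phi''\geq-\phi/2$ everywhere.
\end{itemize}
As a function on $N$, it satisfies $\nabla^2\phi\geq-\frac12\phi h$. Let $0\leq\chi(t)\leq1$ be supported in $(-1,1)$ and equal to $1$ for $|t|\leq2\eps$. Put
$$
g_\tau=h+\Phi_\tau^2dt^2,\qquad \Phi_\tau=1-\tau\chi+\tau\chi\phi .
$$
This path is nondecreasing. Since $\Phi_\tau\geq\tau\chi\phi$, formula \eqref{eq-lapse} gives $K\leq\frac12$. So $g_1$ is reachable.

On $\{2\eps<s<4s_0,\ |t|<2\eps\}$ the metric $g_1$ is the product of $\partial U$ with the flat annular sector
$$
k=ds^2+s^2d\vartheta^2,\qquad\vartheta=t/\eps\in(-2,2).
$$
In the Cartesian coordinates $y=s\sin\vartheta$, $z=s\cos\vartheta$, the two totally geodesic sheets $t=\pm\pi\eps/2$ lie on the same line $z=0$.

Next we join these sheets, avoiding the tip of the sector. Let $0\leq\xi(y)\leq1$ equal $1$ for $|y|\leq2s_0$ and $0$ for $|y|\geq3s_0$. The curve
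$$
\gamma=\{z=\delta\xi(y),\ |y|<4s_0\}
$$
lies in the annular sector, because $\delta>2\eps$. Put $\Xi(y,z)=(y,z-\delta\xi(y))$. Let $\omega(z)$ equal $1$ for $|z|\leq s_0/8$ and $0$ for $|z|\geq s_0/4$, and define
$$
k'=k+\omega(z)\,(\Xi^*k-k).
$$
The difference $k'-k$ is supported in $\{2s_0\leq|y|\leq3s_0,\ |z|\leq s_0/4\}$, a compact subset of the annular sector. It is $O(\delta)$ in $C^2$, independently of $\eps$. For small $\delta$ the linear path from $k$ to $k'$ therefore has $K\leq\frac12$. By (R), the modified metric on $\Sph^3$ is reachable after an enlargement by a factor $1+O(\delta)$.

Near $\gamma$ we have $k'=\Xi^*k$, so $\gamma$ is a geodesic of $k'$ with arc length $y$. Hence
$$
(\partial U\times\gamma)\ \cup\ \big(\{s\geq3s_0\}\times\{t=\pm\pi\eps/2\}\big)
$$
is a closed totally geodesic surface isometric to $DU$. Take $\delta$ small and apply Lemma \ref{lem-basic}(c).
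\end{proof}

\subsection{Closing up a hexagon}

Glue six unit squares cyclically around a common vertex. The result is a right-angled hexagon with one cone point, of angle $3\pi$. Fix a convex function $\psi$ with $\psi(s)=s$ near $0$ and $\psi(s)=\frac32(s-c)$ for $s\geq\frac12$, where $0<c<\frac12$. For $0<\delta\leq1$, let $H_\delta$ be the hexagon in which the cone point is replaced by the smooth cap
$$
ds^2+\delta^2\psi(s/\delta)^2d\vartheta^2 .
$$
It has $K\leq0$ and is flat near its boundary. Its sides are given the types I and II alternately. We write $H=H_1$.

Fix $\eps,R>0$. A \emph{patch} is a surface obtained from $\eps H$ by finitely many operations of the following kind. The \emph{faces} of a patch $F$ are the maximal smooth pieces of its boundary, and two faces are \emph{adjacent} if they share a corner. Each face has a type, and faces of the same type are disjoint. Given a nonempty set $P$ of faces of one type, we glue two copies of $F$ along $P$. This gives a patch $D_PF$ and a folding map $D_PF\to F$.

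A path from a face $e$ to a face $q$ is \emph{essential} if its lift to the universal cover of $F$ joins disjoint lifts of $e$ and $q$. The universal cover is CAT(0) with right-angled corners, which gives two facts.

\smallskip
\noindent(E1) A shortest essential path from $e$ to $q$ is a geodesic orthogonal to both faces.

\smallskip
\noindent(E2) A nonconstant geodesic from $e$ to $q$ that is not contained in $q$ is essential if it is orthogonal to $e$, or if $e$ and $q$ have the same type.

\smallskip
\noindent Fact (E1) follows from the first variation formula. Fact (E2) holds because the lifted faces are convex, and a triangle with two right angles is degenerate.

A set $Q$ of faces of one type is \emph{$a$-sparse} if every essential path from $e$ to $q$ has length at least $a$, whenever $q\in Q$ and $e$ belongs to $Q$ or is adjacent to a member of $Q$. Every such set is $a$-sparse for some $a>0$. A patch is \emph{good} if each single face is $R$-sparse. The hexagon $\eps H$ is good, since it has no essential paths between equal or adjacent faces.

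\begin{lemma}\label{lem-good}
If $F$ is good and $P$ is $R$-sparse, then $D_PF$ is good.
\end{lemma}

\begin{proof}
Suppose not. By (E1), there is a geodesic $\sigma$ of length less than $R$ which is orthogonal to two equal or adjacent faces $e,e'$ of $D_PF$. Their images in $F$ are also equal or adjacent. If $\sigma$ lies in one copy of $F$, then it is essential there by (E2), and $F$ is not good.

Otherwise $\sigma$ crosses $P$ transversally. It does so only once, because a piece between consecutive crossings would be an essential path from $P$ to $P$. Its endpoints are not on $P$, since otherwise it would run along $P$. So they lie in different copies of $F$.

The set $e\cup e'$ is connected, so one of the two faces, say $e$, meets $P$. Then the image of $e$ is adjacent to a member of $P$. The part of $\sigma$ from $e$ to $P$ is essential by (E2) and is shorter than $R$. This contradicts the sparseness of $P$.
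\end{proof}

\begin{lemma}\label{lem-close}
Let $Q$ be a set of faces of one type in a good patch $F$. After finitely many doublings along $R$-sparse sets of faces lying over $Q$, we obtain a good patch with no face lying over $Q$.
\end{lemma}

\begin{proof}
Suppose that $Q$ is $a$-sparse with $a=2^{-k}R$. We argue by induction on $k$, for all good patches at once. If $k=0$, we double along $Q$.

Let $k\geq1$ and $Q=\{q_1,\dots,q_m\}$. We remove the faces over $q_1,q_2,\dots$ in turn. Suppose that doublings over $q_1,\dots,q_{i-1}$ have produced a good patch $F'$ with no face over any of them. Let $Q'$ be the set of faces of $F'$ over $q_i$. We claim that $Q'$ is $2a$-sparse. The induction hypothesis then removes $Q'$, and the lemma follows.

Let $\sigma$ be a shortest essential path from $e$ to $q'\in Q'$, where $e$ belongs to $Q'$ or is adjacent to a member of $Q'$. It is orthogonal to both faces. The image $\bar e$ of $e$ in $F$ is equal or adjacent to $q_i$. The image of $\sigma$ in $F$ is a broken geodesic, reflected on $q_1\cup\dots\cup q_{i-1}$. It does not run along one of these faces, because they are disjoint from $q_i$.

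If there is no reflection, the image is essential by (E2). Since $F$ is good, its length is at least $R\geq2a$. If there is a reflection, the first piece leaves $\bar e$ orthogonally and ends on a face of $Q$. The last piece, reversed, leaves $q_i$ orthogonally and ends on a face of $Q$. Both pieces are essential, so each has length at least $a$. This proves the claim.
\end{proof}

\begin{proposition}\label{prop-surf}
Let $n\geq4$. There is a constant $C_0$ such that, for arbitrarily large $\ell$, there is a closed connected surface $S$ of constant curvature $-\ell^2$ with these properties.
\begin{itemize}
\item[(a)] The product of $S$ with the Euclidean ball $B_6\subset\RR^{n-3}$ is isometric to a region of a reachable sphere $\Sph^{n-1}$.
\item[(b)] $S$ retracts onto an embedded simple cubic graph $\GG$, whose edges have length at most $C_0/\ell$.
\end{itemize}
\end{proposition}

\begin{proof}
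For a patch $F$, let $\widehat F$ be obtained by attaching a flat rectangle $e\times[0,R]$ along each face $e$, and a flat square $[0,R]^2$ at each corner. Take four copies of $\widehat F$, indexed by $\ZZ_2^2$. Glue the copies that differ in the first index along their sides of type I, and those that differ in the second index along their sides of type II. This gives a smooth closed surface $N(F)$ with $K\leq0$.

\smallskip
\emph{The first surface.} Let $N_\delta$ be the orientable surface obtained by gluing four copies of $H_\delta$ in the same pattern, and call its metric $h_\delta$. Then
$$
N(\eps H)=(R+\eps)N_\delta,\qquad\delta=\eps/(R+\eps).
$$
We identify the surfaces $N_\delta$ with one another as follows. On the discs $s\leq\frac12$ we use the coordinates $(s,\vartheta)$. At distance at least $\frac34$ from the original cone points we use the original flat structure. On the annuli in between we use diffeomorphisms depending smoothly on $\delta\in[0,1]$.

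By convexity, $\delta\psi(s/\delta)$ is nonincreasing in $\delta$. On the annuli, the metrics depend smoothly on $\delta\in[0,1]$. Hence $\partial_\delta h_\delta\leq Ch_\delta$, with $C$ independent of $\delta$. Thus $e^{C(1-\delta)}h_\delta$ is nondecreasing as $\delta$ decreases. By Lemma \ref{lem-basic}(a) and (b), there is $R\geq10$ such that $\lambda N_\delta$ is attainable for all $\lambda\geq R$ and all $\delta\in(0,1]$. We fix this $R$. Then $N(\eps H)$ is attainable for every $\eps$.

\smallskip
\emph{One doubling.} Let $P$ be an $R$-sparse set of faces of a patch $F$. Remove from $N(F)$ the rectangles along $P$ and the squares at their ends. What remains is a subsurface $U$ with geodesic boundary, and $DU=N(D_PF)$.

Consider a geodesic in $U$ that enters a rectangle or a square while moving away from $F$. It keeps moving away for a length at least $R$, and during this time it cannot meet $\partial U$ orthogonally. So a segment of length less than $R$, orthogonal to $\partial U$ at both ends, either lies in a copy of $F$ or crosses a rectangle $e\times[0,R]$ parallel to $e$. In both cases $F$ contains a segment of the same length orthogonal to $P$ at both ends. This is impossible, by (E2).

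Proposition \ref{prop-double} therefore applies, also after any enlargement. It shows that if $\lambda N(F)$ is attainable for all $\lambda>1$, then so is $\lambda N(D_PF)$.

\smallskip
\emph{The last surface.} Let $\eps$ be small. Apply Lemma \ref{lem-close} to the faces of type I of $\eps H$, obtaining a patch $F_1$. Apply it again to all the faces of $F_1$, obtaining a closed patch $F_2$. As $N(F_2)$ consists of four copies of $F_2$, the surface $2F_2$ is attainable.

The patch $F_1$ retracts onto the cubic graph $\GG$ dual to its decomposition into hexagons, and $F_2$ folds onto $F_1$. The graph is simple, because two sides of one small hexagon never lie in the same $R$-sparse set.

The hyperbolic metric conformal to $h_1$ on $N_1$ is invariant under the reflections. A multiple of it has the form $e^{2\omega}h_1$ with $\omega\geq0$. The function $\omega$ descends to $H$ and lifts to a smooth function on $F_2$. Multiplying the metric of $2F_2$ by $e^{2\tau\omega}$ gives a nondecreasing path with $K\leq0$. By Lemma \ref{lem-basic}(b), its endpoint is attainable. It has constant curvature of order $-\eps^{-2}$, and the edges of $\GG$ have length $O(\eps)$.

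This proves the proposition for $n=4$. For larger $n$, apply Lemma \ref{lem-basic}(d) with $\lambda=2$ a total of $n-4$ times.
\end{proof}

\section{Proof of Theorem \ref{teo1}}\label{sec-proof}

We first build one manifold for each surface given by Proposition \ref{prop-surf}, and then join these manifolds. The statement on the asymptotic rank will follow from the next lemma, which is proved at the end of the section.

\begin{lemma}\label{lem-rank}
A Cartan--Hadamard $n$-manifold with $\scal\leq-1$ has asymptotic rank at most $n-1$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{teo1}]
Let $(S,h)$ and $\GG$ be as in Proposition \ref{prop-surf}. Below, $S$ will twice be enlarged by a factor at most $3$. We keep the notation, so that $-\ell^2$ always denotes its current curvature. Property (b) is not affected.

If $n\geq5$, choose signs $\varsigma$ on $\GG$ satisfying \eqref{eq-mss}. The integer cochain $(1-\varsigma)/2$ defines a class in $H^1(\GG;\ZZ)$. Pull it back to $S$ by the retraction, and let $\alpha$ be a closed $1$-form representing $\pi$ times this class. For $w\in\RR^{n-3}$ put
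$$
Jw=(-w_2,w_1,0,\dots,0),\qquad Dw=dw-\alpha\,Jw .
$$
This is a flat connection. Along a cycle of $\GG$, its holonomy on the $(w_1,w_2)$-plane is the product of the signs. If $n=4$, put $\alpha=0$ and $J=0$.

\medskip
\noindent\textbf{Step 1:} \emph{a convex neighbourhood of the cone.}
By Lemma \ref{lem-cone}, there is a Cartan--Hadamard manifold with $\scal<0$ and centre $o$ which, for $r\geq r_0$, is the cone over a sphere containing $S\times B_6$. Write $z=|w|$ on $S\times B_6$, and let $0<\delta<1$ be small.

Choose a nondecreasing function $V(z)$ which equals $\max(z-\delta,0)$ for $z\leq3$ and is constant for $z\geq5$. We require that $V$ be smooth and satisfy $V''+V\geq0$ for $z>\delta$. Extend it as a constant to the rest of the sphere.

Where $V>0$, the Hessian of $rV$ vanishes in the radial direction. Its tangential part is $r(\nabla^2V+Vg_{\mathrm{link}})$, which is nonnegative. Fix $c>r_0\max V$, and put $\Psi=\max(rV,c)$ for $r\geq r_0$ and $\Psi=c$ for $r\leq r_0$. Then $\Psi$ is convex, and smooth where $\Psi>c$. For $r\geq r_1:=4c/\delta$, the set $\{\Psi<2c\}$ lies in $\{z\leq\frac32\delta\}$.

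\medskip
\noindent\textbf{Step 2:} \emph{twisting and widening the tube.}
On $S\times\overline B_{2\delta}$ consider the path
$$
h+|dw-\tau\alpha\,Jw|^2,\quad0\leq\tau\leq1,
$$
followed by the path
$$
h+\mu^2|Dw|^2,\quad1\leq\mu\leq1/\delta .
$$
Since $\alpha$ is closed, all these metrics are locally products and have $K\leq0$. Along the first path, the derivative is at least $-2\delta\max|\alpha|$ times the metric. The second path is nondecreasing. For small $\delta$, Lemma \ref{lem-slow} applies to their concatenation. We use it, rescaled by $r_1$, to redefine the metric on $\{r\geq r_1,\ z\leq2\delta\}$.

In polar coordinates for $w$, the new metric has the form
$$
dr^2+b(r)^2dz^2+k_{r,z},
$$
where $k_{r,z}$ is a metric in the remaining variables, nondecreasing in $r$ and in $z$. The function $b=|\partial_z|$ is the length of a Jacobi field, so it is convex. Since $b=r$ for $r\leq r_1$, we have $b'\geq1$ and $b\geq r$.

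On this region we redefine $\Psi=\max\big(b(r)(z-\delta),c\big)$. For $z>\delta$ we have
$$
\nabla^2\big(b\,(z-\delta)\big)=(z-\delta)\big(b''dr^2+bb'^2dz^2\big)+\tfrac12\big(b'(z-\delta)\,\partial_rk+b^{-1}\partial_zk\big)\geq0 .
$$
So $\Psi$ is still convex. Let $W=\{\Psi<2c\}$. Its part with $r\geq r_1$ still lies in $\{z\leq\frac32\delta\}$, so $W$ is a smooth open Riemannian manifold with $K\leq0$ and $\scal<0$. It is star-shaped with respect to $o$. The function $r$ is convex on it, and $\{\Psi\leq c',\ r\leq r'\}$ is compact for all $c'<2c$ and all $r'$.

For large $r$ the metric is again conical. We shift $r$, rescale $w$, and shrink the whole metric by a large constant factor. This does not change the link of the cone. After these normalizations we may assume the following.
\begin{itemize}
\item $W$ contains the cone
\begin{equation}\label{eq-cone}
\{r\geq1,\ |w|\leq1\},\qquad g=dr^2+r^2\big(h+|Dw|^2\big).
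\end{equation}
\item $\Psi=c$ on this cone and on the radial segments joining it to $o$.
\item $|r-d(o,\cdot)|\leq1$, and $\scal\leq-\frac2{25}$ on $\{r\leq5\ell\}$.
\end{itemize}
The curvature bound holds on the non-conical part by compactness and the shrinking. On the conical part it holds because the planes tangent to $S$ have curvature at most $-\ell^2/r^2$.

\medskip
\noindent\textbf{Step 3:} \emph{completion.}
Let $\theta$ be a smooth convex function with $\theta(\xi)=0$ for $\xi\leq0$ and $\theta(\xi)=\xi-\frac14$ for $\xi\geq\frac12$. For large $\Lambda$ put
$$
\rho=1-\theta(r-4\ell)-\theta\big(\Lambda(\Psi-\tfrac32c)\big).
$$
This function is smooth and concave. The set $\{\rho\geq0\}$ is compact, star-shaped and contained in $\{r\leq5\ell\}$.

By convexity along radial geodesics, $\partial_r\Psi\geq c/(10\ell+2)$ wherever $\Psi\geq\frac32c$ and $r\leq5\ell$. Where $\rho\leq\frac12$, one of the two terms $\theta$ is at least $\frac14$, so its argument is at least $\frac12$. For large $\Lambda$ we conclude that $|\nabla\rho|\geq1$ on $\{0\leq\rho\leq\frac12\}$.

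Let $M_\ell=\{\rho>0\}$, with the metric $\rho^{-2}g$. It is complete and contractible. By \eqref{eq-conf} it has $K\leq0$ everywhere, $K\leq-1$ where $\rho\leq\frac12$, and $\scal\leq-\frac1{50}$. Its metric coincides with $g$ on the part of \eqref{eq-cone} where $r\leq4\ell$.

We now make $M_\ell$ exactly hyperbolic on a half-space. By the Margulis lemma, some $x_0\in S$ has injectivity radius at least $1/(C\ell)$. Let $q$ be the point with $r=4\ell+\frac54$ and $w=0$ lying over $x_0$. Near $q$ we have $\rho=4\ell+\frac54-r$. So there are coordinates $y=(\rho,y')$ centred at $q$ in which $g=|dy|^2+O(|y|)$. The size of the chart and the $C^2$ norm of $g$ are controlled independently of $\ell$.

Replace $g$ by
$$
g'=g+\chi(|y|/\eta)\,(|dy|^2-g),
$$
where $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. On $\{|y|\leq2\eta\}$, the tensor $g'-|dy|^2$ and its first and second derivatives are $O(\eta)$, $O(1)$ and $O(1/\eta)$. By \eqref{eq-conf}, the curvature of $\rho^{-2}g'$ there is $-1+O(\eta)$. Fix a small $\eta$, independent of $\ell$. Then the curvature is at most $-\frac12$ on the modified region, and the metric is the standard hyperbolic one near the half-space $\Pi_\ell=\{|y|\leq\eta/2\}$. The point $y=(\eta/2,0)$ of $\partial\Pi_\ell$ is at distance at most $C\ell$ from $o$.

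\medskip
\noindent\textbf{Step 4:} \emph{gluing.}
Fix $p\in\HH^n$. Choose pairwise disjoint closed half-spaces $\Pi_i'\subset\HH^n$, not containing $p$, whose distances from $p$ tend to infinity and are at most $Ci$. Choose manifolds $M_{\ell_i}$ with $\ell_i\geq i$. Replace each $\Pi_i'$ by the closure of $M_{\ell_i}\setminus\Pi_{\ell_i}$, gluing by an isometry of the boundary hyperplanes. We let this isometry send the point nearest to $p$ to the point $(\eta/2,0)$.

The result $M$ is smooth, complete and simply connected, with $K\leq0$ and $\scal\leq-\frac1{50}$. After a final rescaling, (i) follows from Lemma \ref{lem-rank}. The other assertions are invariant under scaling, so we check them before rescaling.

\medskip
\noindent\textbf{Step 5:} \emph{the spectrum and the coarse geometry.}
In the $i$-th piece, write $\ell=\ell_i$ and let
$$
\Omega_i=\{\ell<r<3\ell,\ |w|<1\}.
$$
These domains leave every compact set, and
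\begin{equation}\label{eq-dist}
d(p,\cdot)\leq C\ell_i\quad\text{on }\Omega_i .
\end{equation}
The volume element of \eqref{eq-cone} is $r^{n-1}dr\,dA_S\,dw$. Hence $\mathrm{Area}(\partial\Omega_i)\leq C\ell_i^{-1}\vol(\Omega_i)$. Testing with a fixed bump function of $r/\ell$ and $|w|$ gives
\begin{equation}\label{eq-eig}
\lambda_1(\Omega_i)\leq C\ell_i^{-2}.
\end{equation}
This proves (ii).

Let $\GG_i$ be the copy of $\GG$ in $\{r=2\ell,\ w=0\}$. Its edges have length at most $2C_0$. Every ball of $M$ with radius less than $\ell/2$ and centre in $\{r=2\ell,\ |w|\leq\frac12\}$ is contained in $\Omega_i$. Balls of $M$ are contractible, while $\Omega_i$ retracts onto $S$ and onto $\GG_i$. We deduce two facts:
\begin{itemize}
\item such a ball contains no cycle of $\GG_i$;
\item every loop in $(S,h)$ of length less than $\frac14$ is null-homotopic.
\end{itemize}

Suppose that $M$ has property A, and take functions $\phi_j$ satisfying \eqref{eq-A} with $R=2C_0$ and $\eps=\frac12$. For large $i$, the vertices of $\GG_i$ in the support of any one $\phi_j$ span a forest. In a cubic graph, a set of $m$ vertices spanning a forest has at least $m$ outgoing edges. Applying this to the superlevel sets of $\phi_j$ gives
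$$
\sum_v\phi_j(v)\leq\sum_{e=vv'}|\phi_j(v)-\phi_j(v')| .
$$
Sum over $j$. If $\GG_i$ has $\nu$ vertices, and hence $\frac32\nu$ edges, we obtain $\nu\leq\frac34\nu$. This contradiction proves (iii).

Now let $n\geq5$. By the choice of $\alpha$, there are vectors $w_v$ of length $\frac12$ in the $(w_1,w_2)$-plane, one for each vertex $v$, such that parallel transport along an edge $e=vv'$ takes $w_v$ to $\varsigma(e)w_{v'}$. Let $v^\pm\in\Omega_i$ be the points $(2\ell,v,\pm w_v)$. The horizontal lifts of $e$ have length at most $2C_0$. They join $v^\pm$ to $v'^{\pm}$ if $\varsigma(e)=1$, and to $v'^{\mp}$ if $\varsigma(e)=-1$.

We claim that $d(v^+,v^-)\geq\ell/4$. A shorter path would stay in $\Omega_i$ and project to a loop in $(S,h)$ of length less than $\frac14$. This loop is null-homotopic, so its holonomy is trivial. In a parallel frame along it, $w$ must therefore move from $w_v$ to $-w_v$. By \eqref{eq-cone} this takes length at least $\ell$, which proves the claim.

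Suppose that $F$ is a coarse embedding of $M$ into a Hilbert space, and put $y(v)=F(v^+)-F(v^-)$. Then
$$
\|y(v)\|\geq\omega_-(\ell_i/4),\qquad\|y(v)-\varsigma(e)y(v')\|\leq2\omega_+(2C_0).
$$
Inequality \eqref{eq-mss} gives
$$
(3-2\sqrt2)\,\omega_-(\ell_i/4)^2\leq6\,\omega_+(2C_0)^2 .
$$
This is false for large $i$, and (iv) follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem-rank}]
Suppose that the asymptotic rank is at least $n$. For arbitrarily small $\eps$ and arbitrarily large $R$, there is then a continuous map $\phi$ from the closed Euclidean $n$-ball of radius $R$ to $M$ which changes distances by at most $\eps R$. Continuity is obtained by geodesic coning over a fine triangulation. Put $x=\phi(0)$.

For $|a|=R$, the points $\phi(a)$ and $\phi(-a)$ do not lie on the same ray from $x$. By Borsuk's theorem, the boundary sphere has odd winding number around $x$. Its image avoids $B_{R/2}(x)$, so the image of $\phi$ contains this ball.

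Let $p_i^\pm=\phi(\pm Re_i/4)$ and $d_i^\pm=d(p_i^\pm,\cdot)$. Fix a small $\eta=\eta(n)$ and put $s=\delta R$, where $\delta$ and $\eps$ are small in terms of $\eta$. Let $y\in B_{3s}(x)$. By triangle comparison, for $i\neq j$ and all signs, the angle at $y$ between $p_i^\pm$ and $p_j^\pm$ is at most $\frac\pi2+\eta$.

Prolong the geodesic from $p_i^+$ to $y$ by the length $R/4$. Its endpoint lies in the image of $\phi$, and its distances from $x$ and $p_i^+$ force it to be close to $p_i^-$, relative to $R$. A second comparison gives, on $B_{3s}(x)$,
$$
|\nabla d_i^++\nabla d_i^-|\leq\eta,\qquad|\langle\nabla d_i^+,\nabla d_j^+\rangle|\leq2\eta\quad(i\neq j).
$$

The map $(d_1^+,\dots,d_n^+)$ therefore has Jacobian at least $\frac12$ on this ball. It is also injective there. Indeed, along any unit speed geodesic in the ball, one of the functions $d_i^\pm$ has initial derivative at least $1/(2\sqrt n)$. This bound persists by convexity, and so $d_i^+$ is strictly monotone. It follows that
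$$
\vol(B_{3s}(x))\leq2(6s)^n .
$$

For $b=d_i^+$, the Bochner formula and $\nabla^2b\geq0$ give
$$
-\ricc(\nabla b,\nabla b)=|\nabla^2b|^2+\langle\nabla b,\nabla\Delta b\rangle\leq\operatorname{div}(\Delta b\,\nabla b).
$$
The left side and $\Delta b$ are nonnegative. Integrating by parts twice against Lipschitz cut-off functions, we get
$$
\int_{B_s(x)}-\ricc(\nabla b,\nabla b)\leq\frac1s\int_{B_{2s}(x)}\Delta b\leq\frac{\vol(B_{3s}(x))}{s^2}.
$$
The gradients $\nabla d_i^+$ are almost orthonormal, so $-\sum_i\ricc(\nabla d_i^+,\nabla d_i^+)\geq-\frac12\scal\geq\frac12$. Hence $\vol(B_s(x))\leq Cs^{n-2}$. For large $s$ this contradicts the Euclidean lower bound for the volume of balls.
\end{proof}

\section{The Poisson equation and negatively curved examples}\label{sec-cor}

\begin{proof}[Proof of Corollary \ref{cor-1}]
Let $M$ be the manifold constructed above, and suppose that $u$ is a bounded solution. Put $v=u-\inf u+1$, so that $v$ is bounded and at least $1$. For $\phi\in C_c^\infty(\Omega_i)$, integration by parts gives
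$$
\int\frac fv\,\phi^2=\int\Big(\frac{2\phi}{v}\langle\nabla v,\nabla\phi\rangle-\frac{\phi^2}{v^2}|\nabla v|^2\Big)\leq\int|\nabla\phi|^2 .
$$
For large $i$ we have $f>0$ on $\Omega_i$, and \eqref{eq-eig} yields
$$
\inf_{\Omega_i}f\leq\lambda_1(\Omega_i)\sup v\leq C\ell_i^{-2}.
$$
By \eqref{eq-dist}, the infimum of $d(p,\cdot)^2f$ over $\Omega_i$ stays bounded. Since the domains $\Omega_i$ leave every compact set, this contradicts the hypothesis on $f$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-2}]
Let $(M,g)$ be the manifold of Theorem \ref{teo1} in dimension $n-1$. Give $\RR\times M$ the metric $dt^2+e^{2t}g$. It is complete and simply connected, with $K\leq-1$.

The product of $\RR$ with a geodesic of $M$ is a totally geodesic hyperbolic plane. Hence the distance $d'$ between $(0,x)$ and $(0,y)$ satisfies
$$
d_M(x,y)=2\sinh(d'/2).
$$
Thus $M$ embeds coarsely into $\RR\times M$, and the two assertions follow from parts (iii) and (iv) of Theorem \ref{teo1}.
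\end{proof}

\end{document}
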